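\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hphi}{\widehat{\phi}}
\newcommand{\pD}[1]{{}^pD^{\le #1}}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Ratios Conjecture beyond $(-2,2)$]{An Orthogonal Test of the Ratios Conjecture Beyond $(-2,2)$ over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

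\begin{abstract}
Under GRH, the 1-level densities of the even and odd newforms of prime level agree with the Ratios Conjecture when the Fourier transform of the test function is supported in $(-2,2)$. This interval is the limit of what the Riemann Hypothesis gives. We go past it, for every prime level and with no average over the level, for newforms over $\F_q(t)$ with $q$ fixed and large. For each sign, the prediction of the Ratios Conjecture holds unconditionally, with a power savings, for support up to any $\sigma<13/6$. It follows that more than $59\%$ of the even forms have non-zero central value. The main step is a bound for Kloosterman sums over primes that saves a power over the Riemann Hypothesis. The hypersurface governing this sum has a singular locus large enough to produce a main term, and we show that it does not contribute one for the primes.
\end{abstract}

\maketitle
\tableofcontents

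\section{Introduction}

\subsection{Background}

The Ratios Conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ} turns a short formal calculation into a prediction for the zero statistics of a family of $L$-functions. The prediction includes the lower order terms and puts no restriction on the support. Much less can be proved. Assuming GRH, Iwaniec, Luo and Sarnak \cite{ILS} showed that the even and odd newforms of squarefree level $N\to\infty$ have the 1-level densities conjectured by Katz and Sarnak \cite{KaSa}, provided the Fourier transform of the test function is supported in $(-2,2)$. For prime $N$, Miller and Montague \cite{MM} showed that in this range the densities agree with the Ratios Conjecture up to a power savings.

To enlarge the interval in the weight aspect, Iwaniec, Luo and Sarnak had to assume their Hypothesis S, an estimate for exponential sums over primes which is not known to follow from GRH. Larger intervals have since been reached by averaging over the level. Under GRH, Baluyot, Chandee and Li \cite{BCL} obtain $(-4,4)$, and Chandee, Li and Milinovich \cite{CLM} obtain $(-3,3)$ for each sign. For an individual prime level we know of no result beyond $(-2,2)$, over any global field.

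Over $\F_q(t)$ with $q$ large, geometry has gone far beyond the Riemann Hypothesis for some families on ${\rm GL}(1)$. Sawin \cite{Sa} treats Dirichlet characters to a squarefree modulus (compare \cite{DPR} over $\mathbb{Q}$), and Wang \cite{Wa}, building on \cite{BDPW,MPPRW}, treats quadratic characters. The first argument uses that only finitely many singular points matter, and the second that the family is parametrized by a configuration space. Newforms have neither property.

We now fix notation. Let $q\ge 11$ be a power of a prime $p\ge5$, and let $F=\F_q(t)$. A \emph{prime} is a closed point of $\PP^1$. Divisors are effective and written multiplicatively, $|D|=q^{\deg D}$, and $\Lambda,\mu,\varphi$ have their usual meanings, with $\Lambda(P^j)=\deg P$. We write $\zeta(s)=(1-q^{-s})^{-1}(1-q^{1-s})^{-1}$.

Let $N$ be a prime of degree $n\ge6$, and let $H(N)$ be the set of cuspidal automorphic representations of ${\rm PGL}_2(\A_F)$ of conductor $N$. By Drinfeld \cite{Dr} and Deligne \cite{De}, each $f\in H(N)$ satisfies the Ramanujan bound, and
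\begin{equation}
L(s,f)\ =\ \sum_D\frac{\lambda_f(D)}{|D|^s}\ =\ \det\left(1-q^{1/2-s}\Theta_f\right)
\end{equation}
for an orthogonal matrix $\Theta_f$ of size $n_0=n-4$. Let $\epsilon_f$ be the sign of the functional equation and $H^\pm(N)=\{f:\epsilon_f=\pm1\}$. We use the harmonic weights $\omega_f$, which are proportional to $1/L(1,\Ad f)$ and have sum $1+O(|N|^{-1})$. With $R=q^{n_0}$, the 1-level density is
\begin{equation}
D_{1,H^\pm(N)}(\phi)\ :=\ \sum_{f\in H^\pm(N)}2\omega_f\sum_{L(1/2+i\gamma,f)=0}\phi\left(\gamma\frac{\log R}{2\pi}\right),
\end{equation}
where $\phi$ is an even Schwartz function and $\hphi$ has compact support. We keep $q$ fixed and let $n\to\infty$. Unless we say otherwise, implied constants may depend on $q$ and $\phi$. The letter $B$ denotes an \emph{absolute} constant, which may change from line to line.

\subsection{The Ratios Conjecture's Recipe}\label{sec:recipe}

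The recipe predicts the average of $L(\frac12+\alpha,f)/L(\frac12+\gamma,f)$ as follows.
\begin{enumerate}
\item Replace the numerator by the two sums in its approximate functional equation, and the reciprocal of the denominator by its Dirichlet series.
\item Average over the family, keeping only the diagonal term of the Petersson formula.
\item Complete all the sums.
\end{enumerate}
Differentiating in $\alpha$ at $\alpha=\gamma$ gives the average of $L'/L$, and so the 1-level density.

\subsection{Main Results}

For $d\ge1$ put
\begin{equation}\label{eq:ab}
a_d\ =\ q^{-d/2}\sum_{\deg P=d/2}\deg P,\qquad b_d\ =\ \left(1-\frac1q\right)\sum_{\deg C=(d-n_0)/2}\frac{\mu^2(C)}{\varphi(C)},
\end{equation}
where empty sums are zero. The calculation of \cite{MM} has the following counterpart.

\begin{thm}\label{thm:pred}
The Ratios Conjecture's prediction for $D_{1,H^\pm(N)}(\phi)$ is
\begin{equation}\label{eq:pred}
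\hphi(0)+\frac{2}{n_0}\sum_{d\ge1}\hphi\left(\frac{d}{n_0}\right)(a_d\mp b_d).
\end{equation}
As $n\to\infty$ this tends to the Katz--Sarnak value for ${\rm SO(even)}$, respectively ${\rm SO(odd)}$:
\begin{equation}\label{eq:KS}
\hphi(0)+\frac12\int_{-\infty}^\infty\hphi(y)\,dy\mp\frac12\int_{|y|>1}\hphi(y)\,dy.
\end{equation}
\end{thm}

Our main result confirms the prediction past $(-2,2)$.

\begin{thm}\label{thm:main}
Let $2\le\sigma<13/6$ and $\supp\hphi\subseteq[-\sigma,\sigma]$. For every prime $N$ and both signs, $D_{1,H^\pm(N)}(\phi)$ equals \eqref{eq:pred} up to an error
\begin{equation}
O\left(|N|^{\frac\sigma2-\frac{13}{12}+\frac{\log B}{\log q}}\right).
\end{equation}
In particular, if $q\ge q_0(\sigma)$ the prediction holds with a power savings, and the density tends to \eqref{eq:KS}.
\end{thm}

Support $(-2,2)$ gives the non-vanishing proportions $9/16$ and $15/16$ of \cite{ILS}. We obtain the following, in which forms are counted without weights.

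\begin{cor}\label{cor:nonv}
Let $\varepsilon>0$ and $q\ge q_0(\varepsilon)$. For every prime $N$ of sufficiently large degree, the proportion of $f\in H^+(N)$ with $L(\frac12,f)\ne0$ is at least $\frac{100}{169}-\varepsilon$, and the proportion of $f\in H^-(N)$ with $L'(\frac12,f)\neq0$ is at least $\frac{160}{169}-\varepsilon$.
\end{cor}

These results rest on an estimate for Kloosterman sums. Let $V_d$ be the space of binary forms of degree $d$. We view them as polynomials of degree at most $d$, a drop in degree counting as a zero at $\infty$. Let $C$ be a divisor of degree $e$, cut out by $c\in V_e$. For a section $w$ of $\cO(e-2)$ on $C$, let $\rho(w)$ be the sum of the residues of $w\,dt/c$ at the geometric points of $C$. Fix a non-trivial additive character $\psi$ of $\F_q$. For a form $a$, and $d=2e-4+\deg a$, put
\begin{equation}\label{eq:S}
\Kl_a(M;c)=\sum_{\substack{u,v\bmod c\\ auv\equiv M\bmod c}}\psi(\rho(u+v)),\qquad S_a(C)=\sum_{0\ne M\in V_d(\F_q)}\Lambda(M)\Kl_a(M;c).
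\end{equation}
Here $u$ and $v$ are sections of $\cO(e-2)$ on $C$, and $\Lambda(M)$ is $\Lambda$ of the divisor of $M$. The sum $S_a(C)$ does not depend on the choice of $c$. The Riemann Hypothesis for Dirichlet $L$-functions gives $S_1(C)\ll eq^{2e-2}$.

\begin{thm}\label{thm:kl}
If $C$ has degree $e$, and $r\ge6$ of its geometric points are simple, then
\begin{equation}
|S_1(C)|\ \le\ B^e\,q^{2e-2-\frac12\lfloor r/6\rfloor}.
\end{equation}
\end{thm}

For squarefree $C$ and large $q$ this saves almost $|C|^{1/12}$ over the Riemann Hypothesis. It is a level aspect form of Hypothesis S over $\F_q(t)$. Sawin and Shusterman \cite{SS1,SS2} have estimated trace functions over primes and over short intervals, with an emphasis on short sums. Here the primes have size about $|C|^2$.

\begin{rek}
We prove nothing new over $\mathbb{Q}$, and we do not reach the unrestricted support or the square-root error term predicted by the Ratios Conjecture. The constant $B$ is effective, but we have not computed it.
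\end{rek}

\subsection{Discussion}

The Petersson formula expresses the average of $\Tr\Theta_f^d$ through the sums $q^{-d-1}S_1(C)$, with $C$ a multiple of $N$ of degree $d/2+2$. Once $d>2n$ there are many such $C$, and the Riemann Hypothesis does not make even one of these terms small. Its bound is attained if $C$ is prime and $\Lambda$ is replaced by the divisor function, because the top coefficient of $L(s,\chi)^2$ is the square of a Gauss sum. So Theorem \ref{thm:kl} must use a property that separates $\Lambda$ from the divisor function.

Geometrically, $S_1(C)$ counts points on a hypersurface, weighted by a sheaf. This pair is singular along the squares $M=A^2$, which form a projective space $\Delta$ of dimension $e-2$. The usual bound in terms of the dimension of the singular locus returns exactly the Riemann Hypothesis bound. We therefore study the vanishing cycles on $\Delta$.

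When $A$ has a double zero, four zeros of $M$ collide, and the singularity splits off a summand $y_1y_2y_3$. The Milnor fiber of this summand is a two-dimensional torus. The group $S_4$ acts on its $H^1$ by the representation $(2,2)$, which is the only irreducible representation of $S_4$ that is not a hook. Only hooks occur in $\Lambda$, so each double zero gains one cohomological degree. Artin's vanishing theorem lets us restrict to those $A$ with $\lfloor r/6\rfloor$ prescribed double zeros, and the Thom--Sebastiani theorem adds up the gains.

Several ingredients come from earlier work. The sheaves representing $\Lambda$ are those used by Sawin \cite{Sa}. Our treatment of the sign in \S\ref{sec:sign} follows the vanishing cycles method of \cite{Sa} and of Katz's appendix to \cite{Ho}. The idea that perversity lets nearby singularities constrain the lowest Milnor cohomology appears in Dimca and Saito \cite{DS}.

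\section{The Ratios Conjecture}

\subsection{Preliminaries}

We also write $N$ for a form with divisor $N$. For $|z|=1$, let $\lambda_z$ be the multiplicative function with $\lambda_z(P^j)=\sum_{i=0}^jz^{(j-2i)\deg P}$. The following Petersson formula is derived in Appendix \ref{ap:pet}.

\begin{lem}\label{lem:pet}
Let $\eta\in\{0,1\}$, and let $D$ be a divisor of degree $d$ prime to $N$. Then
\begin{multline}
\sum_{f\in H(N)}\omega_f\epsilon_f^\eta\lambda_f(D)+\int_{|z|=1}\lambda_z(D)h_\eta(z)\frac{dz}{2\pi iz}\\
=\ \delta_{D=1,\eta=0}+q^{-1-d/2}\sum_C\ \sum_{{\rm div}\,M=D}\Kl_{N^\eta}(M;c).
\end{multline}
Here $C$ runs over the divisors of degree $e=(d-\eta n)/2+2$ which are divisible by $N$ if $\eta=0$, and prime to $N$ if $\eta=1$. The $j$-th Fourier coefficient of $h_\eta$ is $O(|N|^{-1}q^{-|j|/2})$.
\end{lem}

\subsection{The Ratios Conjecture's Prediction}

We follow \cite[\S2.2]{MM}. Detect the sign by $1\pm\epsilon_f$ and use $L(\frac12+\alpha,f)=\epsilon_fR^{-\alpha}L(\frac12-\alpha,f)$. Ignoring the special shape of the Euler factor at $N$, the recipe of \S\ref{sec:recipe} gives $Y(\alpha,\gamma)\pm R^{-\alpha}Y(-\alpha,\gamma)$ for the weighted average of the ratio over $H^\pm(N)$, where
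\begin{align}
Y(\alpha,\gamma)\ &=\ \prod_P\left(1-\frac1{|P|^{1+\alpha+\gamma}}+\frac1{|P|^{1+2\gamma}}\right)\nonumber\\
&=\ \frac1{\zeta(1+\alpha+\gamma)}\prod_P\left(1+\frac{|P|^{-1-2\gamma}}{1-|P|^{-1-\alpha-\gamma}}\right).
\end{align}
The function $1/\zeta$ vanishes at $1$ with derivative $(1-1/q)\log q$. Differentiating at $\alpha=\gamma=s$, the predicted average of $\frac1{\log q}\frac{L'}{L}(\frac12+s,f)$ is
\begin{equation}\label{eq:logder}
\sum_P\frac{\deg P}{|P|^{1+2s}}\mp\left(1-\frac1q\right)R^{-s}\sum_C\frac{\mu^2(C)}{\varphi(C)|C|^{2s}}\ =\ \sum_{d\ge1}(a_d\mp b_d)q^{-ds}.
\end{equation}

\subsection{Weighted 1-level density from the Ratios Conjecture}

\begin{proof}[Proof of Theorem \ref{thm:pred}]
The zeros are periodic, so Poisson summation gives
\begin{equation}\label{eq:poisson}
D_{1,H^\pm(N)}(\phi)=\frac1{n_0}\sum_{d\in\mathbb{Z}}\hphi\left(\frac d{n_0}\right)\left(T_0(d)\pm T_1(d)\right),\quad T_\eta(d):=\sum_{f}\omega_f\epsilon_f^\eta\Tr\Theta_f^d.
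\end{equation}
Since $\frac1{\log q}\frac{L'}L(\frac12+s,f)=\sum_{d\ge1}q^{-ds}\Tr\Theta_f^d$, equation \eqref{eq:logder} predicts $a_d\mp b_d$ for $T_0(d)\pm T_1(d)$. This gives \eqref{eq:pred}.

We have $a_d\to1$ along even $d$. Also $\sum_C\mu^2(C)\varphi(C)^{-1}x^{\deg C}$ equals $(1-x)^{-1}(1-x/q)^{-1}$ times an Euler product which converges for $|x|<\sqrt q$ and is $1$ at $x=1$. Hence $b_d\to1$ as $d-n_0\to\infty$ through even values. So \eqref{eq:pred} is, up to $o(1)$, a Riemann sum for \eqref{eq:KS}.
\end{proof}

\section{Number Theory}

We deduce Theorem \ref{thm:main} from Theorem \ref{thm:kl} and the next proposition. These are proved in \S\ref{sec:kl} and \S\ref{sec:sign}.

\begin{prop}\label{prop:sign}
Let $0\le e<n$ and $d=2e-4+n$. Then
\begin{equation}
\sum_{\deg C=e}S_N(C)\ =\ (q-1)q^d\sum_{\deg C=e}\frac{\mu^2(C)}{\varphi(C)}+O\left(B^dq^{(d+3e)/2+1}\right).
\end{equation}
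\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:pet} with $D=1$ gives $\sum_f\omega_f\epsilon_f^\eta=\delta_{\eta=0}+O(|N|^{-1})$. This handles the term $d=0$ of \eqref{eq:poisson}. Let $1\le d\le13n/6$. The explicit formula reads
\begin{equation}\label{eq:explicit}
\Tr\Theta_f^d=-q^{-d/2}\sum_{\substack{\deg D=d\\ N\nmid D}}\Lambda(D)\lambda_f(D)+q^{-d/2}\sum_{\substack{P\ne N,\ j\ge2\\ j\deg P=d}}\lambda_f(P^{j-2})\deg P+O\left(\frac n{|N|}\right).
\end{equation}
We multiply by $\omega_f\epsilon_f^\eta$ and sum over $f$.

The terms with $j=2$ give $\delta_{\eta=0}a_d+O(n/|N|)$. The terms with $j\ge3$ give $O(n^2q^{-n/6})$. For $d\ge n-4$ this follows from the Ramanujan bound. For smaller $d$ it follows from Lemma \ref{lem:pet}, whose right side is then zero.

We apply Lemma \ref{lem:pet} to the first sum in \eqref{eq:explicit}. Since
\[
\sum_{\deg D=d,\ N\nmid D}\Lambda(D)\lambda_z(D)=q^d(z^d+z^{-d})+O(dq^{d/2}),
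\]
the integral contributes $O(n/|N|)$. The congruence in \eqref{eq:S} has at most $2^eq^e$ solutions, so restoring the term in which $D$ is a power of $N$ costs $O(B^n/|N|)$. Therefore
\begin{equation}
T_\eta(d)\ =\ \delta_{\eta=0}a_d-q^{-1-d}\sum_CS_{N^\eta}(C)+O(B^nq^{-n/6}),
\end{equation}
with $C$ as in Lemma \ref{lem:pet}.

If $\eta=0$ there are $O(q^{e-n})$ divisors $C$, where $e=d/2+2<2n$. None is divisible by $N^2$, so each has at least $n$ simple points. Theorem \ref{thm:kl} gives
\begin{equation}
T_0(d)\ =\ a_d+O\left(B^n(q^{d/2-13n/12}+q^{-n/6})\right).
\end{equation}
If $\eta=1$ then $e=(d-n)/2+2<n$, so every $C$ is prime to $N$. Proposition \ref{prop:sign} gives
\begin{equation}
T_1(d)\ =\ -b_d+O\left(B^n(q^{(d-3n)/4}+q^{-n/6})\right).
\end{equation}
For $d\le\sigma n$ and $\sigma\ge2$, all these errors are $O(B^n|N|^{\sigma/2-13/12})$. The theorem follows from \eqref{eq:poisson}.
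\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonv}]
The proof above applies equally to $\phi(x)=(\frac{\sin\pi\sigma x}{\pi\sigma x})^2$. For this $\phi$, the value \eqref{eq:KS} is $\frac2\sigma-\frac1{2\sigma^2}$ for the even forms and $1+\frac1{2\sigma^2}$ for the odd forms. As $\phi\ge0$ and $\phi(0)=1$, these bound the weighted average order of vanishing at $s=\frac12$, up to $o(1)$. The order has the parity given by the sign. So the two weighted proportions are at least $(1-\frac1{2\sigma})^2-o(1)$ and $1-\frac1{4\sigma^2}-o(1)$. Take $\sigma$ close to $13/6$ and remove the weights by Lemma \ref{lem:weights}.
\end{proof}

\section{Kloosterman Sums over Primes}\label{sec:kl}

\subsection{Preliminaries}

We work over $k=\overline{\F}_q$ with $\Ql$-sheaves. We use the following facts, in which $\pD{b}$ refers to the perverse $t$-structure.

\begin{enumerate}
\item[(F1)] \cite[\S4]{BBD} If $K\in\pD{b}(T)$, then $H^i_c(T,K)=0$ for $i>b+\dim T$. If $T$ is affine, $H^i(T,K)=0$ for $i>b$. Restrictions of $K$ lie in $\pD b$. If $\iota$ is the inclusion of a closed subset locally defined by $j$ equations, then $\iota^!K\in\pD{b+j}$. Any sheaf on $T$ lies in $\pD{\dim T}$.
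\item[(F2)] \cite[\S4]{Il1}, \cite{LZ} For a function $W$, let $\Phi_W(K)$ be the fiber of the map from $K|_{W=0}$ to the nearby cycles. The functor $\Phi_W$ is $t$-exact. It commutes with smooth pullback, with finite pushforward and, up to a twist, with duality.
\item[(F3)] \cite[\S4]{Il2} The complex $\Phi_{W_0+W_1}(K_0\boxtimes K_1)$, restricted to $W_0=W_1=0$, is the local convolution of $\Phi_{W_0}(K_0)$ and $\Phi_{W_1}(K_1)$. In particular, suppose that $\Phi_{W_1}(K_1)_x=E[-j]$, where $E$ is a vector space with trivial inertia action. Then the restriction to $\{W_0=0\}\times\{x\}$ is $\Phi_{W_0}(K_0)\otimes E[-j]$, as one sees by replacing the second factor by a point.
\end{enumerate}

Let $\pi:(\PP^1)^d\to\PP(V_d)$ be the cover obtained by ordering the zeros, and put
\[
\cK^j=\left(\pi_*\Ql\otimes\wedge^j\Ql^{\,d}\right)^{S_d},\qquad \cK=\bigoplus_j\cK^j.
\]
We pull these sheaves back to $V_d\setminus\{0\}$ and extend them by zero. The stalk of $\cK^j$ at $M\neq0$ is the $j$-th exterior power of the permutation module on the distinct zeros of $M$. Thus $\sum_j(-x)^j\Tr({\rm Frob},\cK^j_M)=\prod_{P|M}(1-x^{\deg P})$, and differentiating at $x=1$ gives
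\begin{equation}\label{eq:Lambda}
\Lambda(M)\ =\ -\sum_j(-1)^jj\,\Tr({\rm Frob},\cK^j_M).
\end{equation}
Near a product of coprime forms, $\cK$ is \'etale locally the exterior product of the corresponding sheaves for the factors. The $S_d$-module $\wedge^j\Ql^{\,d}$ contains only hook representations.

In computations we choose the coordinate $t$ so that $\infty$ avoids the finitely many points under discussion. Then $u$ and $v$ lie in $\cO_C=k[t]/(c)$. The pairing $\rho(ww')$ on $\cO_C$ is perfect, and $\ker\rho=V_{e-2}$ by the residue theorem. For $a$ invertible on $C$, put
\begin{equation}
\widehat X_a=\{(M,\lambda,u,v)\in V_d\times\A^1\times\cO_C^2:\ M\equiv\lambda auv\bmod c\},\qquad W=\rho(u+v).
\end{equation}
We give $\widehat X_a$ the sheaf $\cK$ on $\lambda\ne0$, extended by zero.

Let $x$ be a point with $W(x)=0$. Suppose there is a one-parameter family $g_h$ of local automorphisms preserving the sheaf, with $g_0={\rm id}$ and $\frac{d}{dh}W(g_hx)\ne0$ at $h=0$. Near $(0,x)$, the map $(h,y)\mapsto g_hy$ is smooth and the map $(h,y)\mapsto(W(g_hy),y)$ is \'etale. So after a smooth pullback, $W$ is a coordinate on which the sheaf does not depend. It follows that $\Phi_W(\cK)_x=0$. For the same reason, if $W$ is a member of a family of functions, the family of their zero loci is universally locally acyclic at $x$.

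Where $M\ne0$, the sheaf $\cK$ is a summand of a finite pushforward. So it is enough to find such a family, for the constant sheaf on $\lambda\neq0$, at each point above $x$ on the ordered cover. We call $x$ \emph{critical} if neither version of this criterion applies. All the families used below fix $\lambda$.

\begin{lem}\label{lem:crit}
At a critical point the following hold.
\begin{enumerate}
\item[(i)] $u=v=A$ for some $A\in V_{e-2}$.
\item[(ii)] If $M\ne0$, then $A$ vanishes at each zero of $M$ which is not a multiple point of $C$.
\item[(iii)] If $M\ne0$ and $A=0$, then $M$ has a multiple zero at each simple point of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying $u$ by $1+hw$ and $v$ by its inverse changes $W$ with derivative $\rho(w(u-v))$. This vanishes for all $w$, so $u=v$. Then $W=0$ gives (i).

Let $x_1$ be a zero of $M$. If $x_1\notin C$, move it to $x_1'=x_1+h$ and multiply $v$ by $(t-x_1')/(t-x_1)$. The derivative of $W$ is $-\rho(A/(t-x_1))=A(x_1)/c(x_1)$. If $x_1$ is at a simple point $z$ of $C$, use $x_1'=z+(1+h)(x_1-z)$. Multiply $v$ by $1+h$ at $z$, and by $(t-x_1')/(t-x_1)$ on the rest of $C$. The derivative is $A(z)/c'(z)$. This proves (ii).

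If $A=0$ then $c\mid M$. Suppose that $x_1$ is the only zero of $M$ at a simple point $z$. Substitute $v=(t-x_1)v'$ on the rest of $C$. Then $x_1$ occurs only in the equation at $z$, which can be solved for $x_1$. So $u(z)$ is a free coordinate, and translating it changes $W$ with derivative $1/c'(z)\ne0$. This proves (iii).
\end{proof}

\subsection{The singular locus}

For the rest of this section $a=1$, $d=2e-4$ and $m=\lfloor r/6\rfloor$. The slice $X=\{\lambda=1\}$ of $\widehat X_1$ is an affine space of dimension $d_X=3e-3$. Give $u,v$ weight $1$ and $M$ weight $2$. Let $Y=(X\setminus\{0\})/\mathbb{G}_m$, a weighted projective space, which we regard as a stack with stabilizers of order at most $2$. Let $\iota:Z\to Y$ be the divisor $W=0$. Define $\cC$ by the triangle
\begin{equation}\label{eq:triangle}
\iota^*\cK(-1)[-2]\longrightarrow\iota^!\cK\longrightarrow\cC\longrightarrow,
\end{equation}
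whose first map is given by the class of $Z$.

Let $I$ be the inertia group of $\A^1$ at $0$. The $I$-cohomology of the nearby cycles is the restriction to $W=0$ of the derived pushforward from $W\neq0$. It follows that the pullback of $\cC$ to $X\setminus\{0\}$ is $R\Gamma(I,\Phi_W\cK)$. The functor $R\Gamma(I,-)$ raises perverse degrees by at most one, and descending to $Y$ lowers them by one. So a perverse upper bound for $\Phi_W\cK$, or for a $!$-restriction of it, gives the same bound for $\cC$. In particular $\cC\in\pD{d_X}$, and $\cC$ is supported on critical points. Put
\[
\Delta\ =\ \{(M,u,v)=(A^2,A,A)\}\ \cong\ \PP(V_{e-2}).
\]

\begin{lem}\label{lem:other}
We have $\dim(\supp\cC\setminus\Delta)\le e-2-r/4$.
\end{lem}

\begin{proof}
We use Lemma \ref{lem:crit}. The points with $A=0$ have dimension at most $e-4-r$, by (iii). If $M=0$ then $A$ vanishes at the $r$ simple points, which gives dimension at most $e-2-r$.

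Now suppose $A,M\ne0$ and $M\ne A^2$. By (ii) and the congruence $M\equiv A^2$, every zero of $M$ is a zero of $A$. Let the distinct zeros of $A$ be $x_i$, with multiplicities $\alpha_i$. The point of $Y$ is determined by $A$ up to scaling and by
\[
G=M/A^2=\kappa\prod_i(t-x_i)^{\mu_i},\qquad\mu_i\ge-2\alpha_i.
\]
Fix the $\alpha_i$ and $\mu_i$, and fix those $x_i$ which are simple points of $C$, say $r_0$ of them. Call the remaining $x_i$ free. At the other $r-r_0$ simple points $z$ we have $G(z)=1$.

Consider the Jacobian of these equations in $\kappa$ and the free $x_i$. Its non-zero columns are proportional to $(1)_z$, and to $(1/(z-x_i))_z$ for $p\nmid\mu_i$. They form a Cauchy matrix, which has maximal rank. If the rank is $r-r_0$, the solutions have dimension at most $(e-2-r_0)+1-(r-r_0)=e-1-r$.

Otherwise the dimension is at most the number $\nu$ of free $x_i$ with $p\mid\mu_i$. Clearly $e-2-\nu\ge r_0$. Since $G\ne1$, it has at least $r-r_0$ poles, counted with multiplicity. A pole not counted by $\nu$ contributes $\alpha_i\ge|\mu_i|/2$ to $e-2-\nu=\sum\alpha_i-\nu$. A pole counted by $\nu$ has $|\mu_i|\ge5$, so $\alpha_i\ge3$, and it contributes $\alpha_i-1\ge|\mu_i|/3$. Hence $e-2-\nu\ge\max(r_0,(r-r_0)/3)\ge r/4$.
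\end{proof}

\subsection{Local structure near a square}

Fix distinct points $t_1,\dots,t_m$ outside $C$. Let $\Sigma\subset\Delta$ be the linear subspace of forms $A$ vanishing to order at least two at each $t_j$. It has dimension $e-2-2m$. For $A\in\Sigma$ write $A=A_0A_1A_2$, where
\begin{itemize}
\item $A_1=\prod(t-t_j)^2$, over the $g=g(A)$ indices for which the order is exactly two;
\item $A_2$ is the monic product over the simple zeros of $A$ outside $C$.
\end{itemize}
Let $c_0$ be the part of $c$ supported on the zeros of $A$. We call $A$ \emph{regular} if
\begin{equation}\label{eq:regular}
\deg A_2\ \ge\ \deg A_0+\deg c_0.
\end{equation}
Stratify $\Sigma$ by the orders of $A$ at the $t_j$ and at the points of $C$, and by the multiplicities of its other zeros.

\begin{lem}\label{lem:strata}
A stratum of codimension $\nu$ in $\Sigma$ has $\nu\ge m-g$. If it is not regular, then $\nu\ge m$.
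\end{lem}

\begin{proof}
Let $n_1$ be the total order of $A$ in excess of two at the $t_j$. Let $n_2$ be its total order on $C$, and $n_3$ its total order at its other multiple zeros. Then $\nu\ge n_1+n_2+n_3/2$ and $n_1\ge m-g$. Moreover
\[
\deg A_2=e-2-2m-n_1-n_2-n_3,\quad\deg A_0\le3n_1+n_2+n_3,\quad\deg c_0\le n_2+e-r.
\]
If \eqref{eq:regular} fails, then $4\nu\ge4n_1+3n_2+2n_3>r-2-2m\ge4m-2$.
\end{proof}

Write the zeros of a monic quartic as $b\pm y_1\pm y_2\pm y_3$, with an even number of minus signs. The group $S_4$ acts on the $y_i$ by permutations and even sign changes. The quartic is
\begin{equation}\label{eq:quartic}
\left((t-b)^2-I_2\right)^2-8I_3(t-b)-4I_4,
\end{equation}
where $I_2=\sum y_i^2$, $I_3=y_1y_2y_3$ and $I_4=\sum_{i<j}y_i^2y_j^2$. Thus $b,I_2,I_3,I_4$ are coordinates on the space $\A^4$ of monic quartics. Let $\cK_4$ be the sheaf $\cK$ on this space.

\begin{lem}\label{lem:block}
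The stalk of $\Phi_{I_3}(\cK_4)$ at a fourth power is concentrated in degree $3$, and inertia acts trivially on it.
\end{lem}

\begin{proof}
By (F2) we may compute on the ordered cover, tensor with $\bigoplus_j\wedge^j\Ql^{\,4}$, and take $S_4$-invariants. The divisor $y_1y_2y_3=0$ is reduced with normal crossings. So the nearby cycles at the origin have $H^1=\Ql^{\,3}/\Ql$ and $H^2=\wedge^2H^1$, with trivial inertia action \cite[\S3]{Il1}. The group $S_4$ acts by permuting the three components. Thus $H^1$ is the representation $(2,2)$. It is not a hook, so it contributes nothing. Only $H^2$ remains, and it lies in degree $3$ of $\Phi$.
\end{proof}

The next lemma separates the double zeros from all the other variables. It uses the simple zeros as free parameters, and needs no information on the singularity coming from $A_0$.

\begin{lem}\label{lem:normal}
Let $A^\circ\in\Sigma$ be regular. \'Etale locally at the point $((A^\circ)^2,A^\circ,A^\circ)$ of $X$, there is a decomposition
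\begin{equation}
X\cong X_0\times(\A^4)^g,\qquad\cK\cong\cK_0\boxtimes\cK_4^{\boxtimes g},\qquad W=W_0+\sum_jI_{3,j},
\end{equation}
where $\cK_0$ is a sheaf and $W_0$ a function on $X_0$. The component indexed by $t_j$ equals $(t-t_j)^4$ exactly when $(t-t_j)^4\mid M$. Moreover $\supp\cC\subseteq\Delta$ near $A^\circ$.
\end{lem}

\begin{proof}
All square roots below are taken \'etale locally, with the evident values at the base point.

\emph{Step 1: coordinates.} Factor $M=M_0M_*$, with $M_0$ near $(A_0^\circ)^2$ and $M_*$ monic. The factor $M_*$ is a product of quadratics $(t-x_i)^2-\delta_i$, one for each zero of $A_2^\circ$, and of $g$ quartics \eqref{eq:quartic}. Write $M_0=A_0^2+\beta$, with $A_0$ near $A_0^\circ$ and $\deg\beta<\deg A_0$. Put $s=\sqrt{M_*}\in\cO_C^\times$.

Split $\cO_C=\cO'\times\cO''$ with $\cO'=k[t]/(c_0)$, and accordingly $\rho=\rho'+\rho''$. On $\cO'$ put $(u,v)=(su_0,sv_0)$. The equation there becomes $u_0v_0=M_0$, which does not involve $M_*$. Let $\gamma=u_0+v_0-2A_0\in\cO'$. On $\cO''$ both $u$ and $v$ are units, and we replace them by the free coordinate $\theta=\sqrt u-\sqrt v$. There $u+v=\theta^2+2s\sqrt{M_0}$. Hence
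\begin{equation}\label{eq:W1}
W=\rho''(\theta^2)+2\rho(sA_0)+\rho'(s\gamma)+\rho''\left(\frac{2s\beta}{A_0+\sqrt{M_0}}\right).
\end{equation}
The sheaf $\cK$ is the exterior product of the sheaves attached to $M_0$, the quadratics and the quartics. It does not depend on the centers $x_i$.

\emph{Step 2: moving the simple zeros.} Let $T$ be the locus where all $\delta_i$, $I_{3,j}$ and $I_{4,j}$ vanish. On $T$, the unit $s$ is the polynomial
\[
A_*=\prod_i(t-x_i)\prod_j\left((t-b_j)^2-I_{2,j}\right),
\]
and $\rho(A_*A_0)=0$ because $A_*A_0\in V_{e-2}$. So $W=\rho''(\theta^2)+\xi(\gamma,\beta)$ on $T$, where $\xi$ is the linear form
\[
\xi(\dot\gamma,\dot\beta)=\rho'(A_*\dot\gamma)+\rho''\left(\frac{2A_*\dot\beta}{A_0+\sqrt{M_0}}\right),\qquad\dot\gamma\in\cO',\quad\deg\dot\beta<\deg A_0.
\]
We claim that the derivative of $\xi$ with respect to the $x_i$ is surjective at the base point. Varying the $x_i$ changes $A_*$ by $A_1^\circ G$, where $G$ is an arbitrary polynomial of degree less than $\deg A_2^\circ$. By the residue theorem, the change in $\xi(\dot\gamma,\dot\beta)$ is
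\[
\sum_{A_0^\circ(x)=0}\Res_x\frac{A_1^\circ G\,(\dot\gamma A_0^\circ-\dot\beta)}{A_0^\circ\,c}\,dt.
\]
By \eqref{eq:regular}, $G$ covers all classes modulo $A_0^\circ c_0$, and $A_1^\circ$ and $c/c_0$ are units to this modulus. If the sum vanishes for every $G$, then $A_0^\circ c_0$ divides $\dot\gamma A_0^\circ-\dot\beta$. This forces $\dot\beta=0$ and then $\dot\gamma=0$, which proves the claim.

We may therefore replace some of the $x_i$ by the coefficients of $\xi$, keeping all the other coordinates. This does not affect the sheaf. Now
\begin{equation}\label{eq:W2}
W=\rho''(\theta^2)+\xi(\gamma,\beta)+\sum_iU_i\delta_i+\sum_j\left(U_j'I_{3,j}+U_j''I_{4,j}\right)
\end{equation}
for some functions $U_i,U_j',U_j''$. By \eqref{eq:W1}, at the base point
\[
U_i=-\rho\left(\frac{A^\circ}{(t-x_i)^2}\right)=\Res_{x_i}\frac{A^\circ\,dt}{(t-x_i)^2c},\qquad U_j'=8\Res_{t_j}\frac{A^\circ\,dt}{(t-t_j)^3c}.
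\]
Both poles are simple, so $U_i$ and $U_j'$ are units.

\emph{Step 3: absorbing the coefficients.} Replace $\delta_i$ by $U_i\delta_i$. Since $U_i$ is locally a square, this preserves the cover $\sqrt{\delta_i}$. For each quartic put $\tilde y_1=\kappa(y_1+\tau y_2y_3)$, and cyclically, where $\kappa$ and $\tau$ are functions on $X$. This substitution is $S_4$-equivariant, and
\[
\tilde y_1\tilde y_2\tilde y_3=\kappa^3\left((1+\tau^2I_2+\tau^3I_3)I_3+\tau I_4\right).
\]
As $I_2$ and $I_3$ vanish at the base point, Hensel's lemma solves $U'\tau=U''(1+\tau^2I_2+\tau^3I_3)$. Since $p\ne3$, we can then choose a unit $\kappa$ so that $\tilde y_1\tilde y_2\tilde y_3=U'I_3+U''I_4$.

These substitutions have invertible diagonal Jacobian at the base point. They are equivariant, so they give new coordinates on $X$ in which $\cK$ has the same description. They preserve the origin and each axis in every $y$-space. In the new coordinates
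\[
W=\rho''(\theta^2)+\xi(\gamma,\beta)+\sum_i\delta_i+\sum_jI_{3,j},
\]
which has the required form.

Finally, apply the criterion preceding Lemma \ref{lem:crit} to translations in $\theta$, $\xi$, $\sqrt{\delta_i}$ and the $\tilde y$. On the support of $\Phi_W\cK$ we find that $\theta$, $\gamma$, $\beta$ and the $\delta_i$ vanish, and that each $y$ lies on an axis. So $M=(A_0A_*)^2$ and $u+v=2A_0A_*$. Together with $u=v$, this puts the point in $\Delta$.
\end{proof}

\begin{lem}\label{lem:gain}
Let $\iota_\Sigma:\Sigma\to\Delta$ be the inclusion. Then $\iota_\Sigma^!(\cC|_\Delta)$ lies in $\pD{d_X+2m}$. Near a regular point $A$ it lies in $\pD{d_X+2m-g(A)}$.
\end{lem}

\begin{proof}
The first statement is (F1). Near a regular point use Lemma \ref{lem:normal}, and let $\iota_g$ be the inclusion of the locus where the $g$ quartics equal $(t-t_j)^4$. By (F3) and Lemma \ref{lem:block}, for any complex $K_0$ on $X_0$,
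\[
\iota_g^*\Phi_W\left(K_0\boxtimes\cK_4^{\boxtimes g}\right)\ \cong\ \Phi_{W_0}(K_0)\otimes E\,[-3g]
\]
for a vector space $E$. Take $K_0$ dual to $\cK_0$, and dualize. The dual of $\cK_4$ is $\cK_4[8]$, so
\[
\iota_g^!\Phi_W(\cK)\ \cong\ \Phi_{W_0}(\cK_0)\otimes E^\vee[-5g].
\]
As $\dim X_0=d_X-4g$, this lies in $\pD{d_X+g}$. Hence so does $\iota_g^!\cC$. Near our point $\cC$ is supported on $\Delta$. Inside $\Delta$, the subspace $\Sigma$ is cut out of the locus of $\iota_g$ by $2(m-g)$ further equations. Now apply (F1).
\end{proof}

\subsection{Completion of the proof}

\begin{prop}\label{prop:vanish}
We have $H^i(Z,\cC)=0$ for $i>d_X+e-2-m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:other} and (F1), $H^i_c(Z\setminus\Delta,\cC)$ vanishes in this range. It remains to treat $H^i(\Delta,\cC)$, for which we have the exact sequence
\[
H^i\left(\Sigma,\iota_\Sigma^!(\cC|_\Delta)\right)\longrightarrow H^i(\Delta,\cC)\longrightarrow H^i(\Delta\setminus\Sigma,\cC).
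\]
The set $\Delta\setminus\Sigma$ is a union of $2m$ affine open sets. So the last group vanishes for $i>d_X+2m-1$, and $2m-1\le e-2-m$.

As $\Sigma$ is proper, we may bound the first group using compactly supported cohomology of the strata. By Lemma \ref{lem:gain} and (F1), a stratum of codimension $\nu$ contributes only in degrees at most
\[
(d_X+2m)+(e-2-2m-\nu)\ =\ d_X+e-2-\nu.
\]
If it is regular, the bound improves to $d_X+e-2-\nu-g$. Lemma \ref{lem:strata} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kl}]
Let $Q=q^\nu$, and form $S_1(C)$ over $\F_Q$. Let $\#Y$ and $\#Z$ be the sums of $\Lambda(M)$ over the $\F_Q$-points of the cones over $Y$ and $Z$, divided by $Q-1$. Since $W$ has weight one,
\begin{equation}\label{eq:count}
S_1(C)\ =\ (Q-1)\#Z-(\#Y-\#Z)\ =\ Q\,\#Z-\#Y.
\end{equation}
For each $j$ consider the Frobenius-equivariant maps
\[
H^{i-2}(Z,\cK^j)(-1)\longrightarrow H^i(Z,\iota^!\cK^j)\longrightarrow H^i(Y,\cK^j).
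\]
By \eqref{eq:triangle} and Proposition \ref{prop:vanish}, the first is an isomorphism for $i>4e-4-m$. So is the second, because $Y\setminus Z$ is affine of dimension $3e-4$.

Expand \eqref{eq:count} by \eqref{eq:Lambda} and the trace formula. The terms with $i>4e-4-m$ cancel. By Deligne's theorem \cite{De}, applied on the coarse spaces, the remaining eigenvalues have weight at most $4e-4-m$. Thus $S_1(C)\ll Q^{2e-2-m/2}$ with a constant independent of $\nu$. Lemmas \ref{lem:descent} and \ref{lem:complexity} give the theorem.
\end{proof}

\section{Terms Involving the Sign of the Functional Equation}\label{sec:sign}

We prove Proposition \ref{prop:sign}. If $e=0$ the sum is $(q-1)(q^d+1)$, so assume $e\ge1$. In this section implied constants depend only on $n$, $e$ and $p$.

Let $C$ be a divisor of degree $e$ over $\F_Q$, and let $a$ be an invertible section of $\cO(n)$ on $C$. Take the part of $\widehat X_a$ where $(u,v)\ne0$ and $(M,\lambda)\ne0$, and divide by the action $(M,\lambda,u,v)\mapsto(\kappa M,\kappa\lambda/\tau^2,\tau u,\tau v)$. The quotient $Y_a$ is a projective bundle over $\PP^{2e-1}$, of dimension $d+e$. Let $Z_a$ be its hypersurface $W=0$. Let $\Xi_a\subset Z_a$ be the closed subset defined by conditions (i) and (ii) of Lemma \ref{lem:crit}. For $C$ prime to $N$, put $s(C)=\max(0,\dim\Xi_N)$.

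\begin{lem}\label{lem:single}
Over $\F_Q$ we have
\begin{equation}
S_N(C)\ =\ (Q-1)Q^d\frac{\mu^2(C)}{\varphi(C)}+O\left(Q^{(d+e+s(C))/2+1}\right).
\end{equation}
\end{lem}

\begin{proof}
Call the main term $\mathcal M$. We first vary $a$. The $M$ not prime to $c$ contribute $O(Q^{e+1})$ to $S_a(C)$. For the others,
\[
\Kl_a(M;c)=\frac1{\varphi(C)}\sum_{\chi\bmod C}\mathfrak g(\chi)^2\chi(a/M),
\]
where the Gauss sums satisfy $|\mathfrak g(\chi)|\le Q^{e/2}$ and $\mathfrak g(1)=\mu(C)$. For $\chi\ne1$, the sum $\sum_M\Lambda(M)\overline\chi(M)$ vanishes unless $\chi$ is trivial on scalars, and is then $O(Q^{d/2+1})$ by Weil's theorem. By Parseval's identity,
\begin{equation}\label{eq:var}
\frac1{\varphi(C)}\sum_a|S_a(C)-\mathcal M|^2\ \ll\ Q^{d+e+2}.
\end{equation}

The substitution $v\mapsto av$ identifies all the $Y_a$. Counting as in \eqref{eq:count}, we find that $S_a(C)-Q\,\#Z_a$ is independent of $a$. Let $U$ be the open set of units $a$ with $\dim\Xi_a\le s(C)$, and put $w=d+e+s(C)$. By Lemma \ref{lem:crit}, the proper family $Z_a$ is universally locally acyclic outside the $\Xi_a$. Along any trait in $U$, the vanishing cycles lie in $\pD{d+e}$ and have support of dimension at most $s(C)$. By (F1) their cohomology vanishes above degree $w$. So for $i>w$ the specialization maps on $H^i(Z_a,\cK^j)$ are isomorphisms, and these groups form lisse sheaves on $U$.

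By \cite{De}, weights greater than $w$ occur only in these degrees. Hence on $U$ we have $\#Z_a=\Tr({\rm Frob},\mathcal E_a)+O(Q^{w/2})$, where $\mathcal E$ is a virtual lisse sheaf whose constituents are pure of weights greater than $w$. By \eqref{eq:var}, the trace of ${\rm pr}_1^*\mathcal E-{\rm pr}_2^*\mathcal E$ on $U\times U$ has mean square $O(Q^w)$, and likewise over every finite extension. The orthogonality relations for pure lisse sheaves, which follow from \cite{De}, force this virtual sheaf to vanish. Therefore
\[
S_a(C)-S_{a'}(C)\ \ll\ Q^{w/2+1}\qquad\text{for all }a,a'\in U(\F_Q).
\]
The constant is uniform in $C$, since Betti numbers are bounded in algebraic families. The complement of $U$ has bounded degree, so for large $Q$ the set $U(\F_Q)$ contains at least half of the units. Take $a=N$ and choose $a'$ using \eqref{eq:var}.
\end{proof}

\begin{lem}\label{lem:few}
For $s\ge1$, the divisors $C$ prime to $N$ with $s(C)\ge s$ lie in a subvariety of $\PP(V_e)$ of dimension at most $e-s/2$.
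\end{lem}

\begin{proof}
Consider first the points of $\Xi_N$ with $\lambda M\ne0$, and normalize $\lambda=1$. Then $M\equiv NA^2\bmod c$, and every zero of $M$ is a zero of $A$. Up to scaling, pairs $(A,M)$ with the latter property form a variety of dimension $e-1$. Since $N$ has $n>e-2$ distinct zeros, $M\ne NA^2$. So each pair occurs for only finitely many $C$. The $C$ for which this part of $\Xi_N$ has dimension at least $s$ therefore form a set of dimension at most $e-1-s$.

If $\lambda=0$ or $M=0$, then $A$ vanishes at all $r$ simple points of $C$, and $A$ determines the point up to finitely many choices. So this part has dimension at most $e-2-r$. The divisors with $e-r\ge s$ have dimension at most $e-s/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
Let $Q=q^\nu$ with $\nu\equiv1\bmod n$. Then $N$ remains prime over $\F_Q$, so it is prime to every $C$ of degree $e$. By Lemma \ref{lem:few}, $\sum_CQ^{s(C)/2}\ll Q^e$. Summing Lemma \ref{lem:single} gives the asserted formula over $\F_Q$ with error $O(Q^{(d+3e)/2+1})$. Lemmas \ref{lem:descent} and \ref{lem:complexity} give the constant $B^d$ over $\F_q$.
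\end{proof}

\appendix

\section{Petersson Formula}\label{ap:pet}

The calculation is standard, and we include it to fix the normalizations. Let $\widehat\cO$ be the ring of integral adeles, and let $\Psi(x)=\psi(\sum_P\Tr\Res_Px\,dt)$. Let $\varpi$ be the idele equal to $t^{-2}$ at $\infty$ and to $1$ elsewhere. The conductor of $\Psi$ is $\varpi\widehat\cO$, which has volume $1/q$ when $F\backslash\A_F$ has volume $1$. Give $K_0(N)$ volume $1$. Put $g_0={\rm diag}(\varpi,1)$, $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, and
\[
\omega_f\ =\ q\left|\int_{F\backslash\A_F}\mathbf f(\mathbf n(x)g_0)\Psi(-x)\,dx\right|^2,
\]
where $\mathbf f$ is a unit newvector of $f$. By the Rankin--Selberg method, $\omega_fL(1,\Ad f)$ is independent of $f\in H(N)$.

\begin{proof}[Proof of Lemma \ref{lem:pet}]
Consider the matrices in $M_2(\widehat\cO)$ whose determinant has divisor $N^\eta D$, whose lower left entry is divisible by $N$, and whose diagonal entries are divisible by $N^\eta$. Let $\mathcal T$ be their image in ${\rm PGL}_2(\A_F)$. Its characteristic function acts on $\mathbf f$ by $q^{d/2}\lambda_f(D)\epsilon_f^\eta$, since $\epsilon_f$ is the Atkin--Lehner eigenvalue. We integrate the automorphic kernel of this function at $(\mathbf n(-x)g_0,\mathbf n(y)g_0)$ against $\Psi(x+y)$, and multiply by $q^{1-d/2}$.

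The small Bruhat cell gives $\delta_{D=1,\eta=0}$. The orbits in the large cell are indexed by $\kappa\in F^\times$, and each gives the integral of $\Psi(x+y)$ over the $(x,y)\in\A_F^2$ with
\[
\begin{pmatrix}x&(xy-\kappa)/\varpi\\ \varpi&y\end{pmatrix}\in\mathcal T.
\]
Scale the matrix so that its determinant has divisor $N^\eta D$, and write $N^\eta C$ for the divisor of the lower left entry. Then $\kappa=M/(N^\eta c^2)$ with ${\rm div}\,M=D$. The remaining conditions say that $x=u/c$ and $y=v/c$, with $N^\eta uv\equiv M\bmod c$. They are invariant under translation by $(\varpi\widehat\cO)^2$, so the integral is $q^{-2}\Kl_{N^\eta}(M;c)$.

On the spectral side there are no cusp forms of level one, and one-dimensional representations contribute nothing. The continuous spectrum is induced from the characters $z^{\deg}$, $|z|=1$, and has Hecke eigenvalues $\lambda_z$. Its $K_0(N)$-fixed vectors have an orthonormal basis supported on the two Bruhat cells at $N$. The local Whittaker integrals of these vectors are $-|N|^{-1}z^{2n}$ and $|N|^{-1/2}$. The Atkin--Lehner operator sends the first to $z^n$ times the second. The other places contribute $(1-z^2)(1-z^2/q)/(1-z^{2n}/|N|)$, up to a monomial. So, up to a constant depending on $q$,
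\[
h_\eta(z)=\left|\frac{(1-z^2)(1-z^2/q)}{1-z^{2n}/|N|}\right|^2\times\begin{cases}|N|^{-1}+|N|^{-2}&\text{if }\eta=0,\\-|N|^{-3/2}(z^n+z^{-n})&\text{if }\eta=1.\end{cases}
\]
Expanding the denominator gives the bound on the Fourier coefficients.
\end{proof}

\section{Passing to a Fixed Field}

We say that a sequence $(T_\nu)$ has \emph{complexity at most $H$} if $T_\nu=\sum_im_i\alpha_i^\nu$, a finite sum with $\sum|m_i|\le H$.

\begin{lem}\label{lem:descent}
If $(T_\nu)$ has complexity at most $H$, and $T_\nu\ll q^{\nu w/2}$ for $\nu\equiv1\bmod n$, then $|T_1|\le Hq^{w/2}$.
\end{lem}

\begin{proof}
Group the $\alpha_i$ by the value of $\alpha_i^n$. The series $\sum_jT_{1+jn}x^j$ converges for $|x|<q^{-nw/2}$. So $\sum m_i\alpha_i=0$ over each group with $|\alpha_i|>q^{w/2}$.
\end{proof}

\begin{lem}\label{lem:complexity}
Formed over the fields $\F_Q$, $Q=q^\nu$, the sums in Theorem \ref{thm:kl} and Proposition \ref{prop:sign} have complexity at most $B^d$. So does the main term of Proposition \ref{prop:sign}, after subtracting a term of size at most $B^dQ$.
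\end{lem}

\begin{proof}
We use Bombieri's theorem \cite{Bo} (see also \cite{Ka}). If an exponential sum involves at most $J$ variables and $J$ equations, and the equations and phase have degree at most $4$, then it has complexity at most $B^J$.

If $M$ vanishes at $\infty$, then $\Lambda(M)=0$ unless $M$ is a constant polynomial, in which case $\Lambda(M)=1$. Otherwise $\Lambda(M)=-\sum_{GG'=M}\mu(G)\deg G$, with $G$ monic. For $\deg G=j\ge1$, $\mu(G)$ is the Ramanujan sum $\sum\psi(x_{j-1})$ over the solutions of $xx'-Gx''=1$ in polynomials of degree less than $j$, where $x_{j-1}$ is the coefficient of $t^{j-1}$ in $x$.

Fix the order of $C$ at $\infty$, and take $c$ monic. At the finite places, write the congruence in \eqref{eq:S} as an equation with a unique quotient. The phase there is a single coefficient of $u+v$. At $\infty$, multiply $u$ and $v$ by the unit part of $c$. This makes the phase linear and the equations at most quartic, even when $c$ varies. So each of our sums is a combination of sums covered by Bombieri's theorem with $J=O(d)$, with coefficients of total size $O(d^3)$.

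For the main term, $\sum_C\mu^2(C)/\varphi(C)=\sum_{j\ge0}\beta_j(Q)Q^{-e-j}$, where $\beta_j(Q)$ is the coefficient of $x^ey^j$ in
\[
\prod_{i\ge1}\left(1+\frac{x^i}{1-y^i}\right)^{\pi_i(Q)}
\]
and $\pi_i(Q)$ counts the primes of degree $i$. It is a polynomial in $Q$ of degree at most $e$. For complex $Q$ with $|Q|=1$ we have $|\pi_i(Q)|\le2$. Cauchy's estimate on $|x|=|y|=1/4$ then bounds the coefficients of $\beta_j$ by an absolute constant times $4^{e+j}$. Now truncate the series at $j=d$.
\end{proof}

\section{Removing the Weights}

\begin{lem}\label{lem:weights}
If $q>2^{12}$, then $\limsup_{n\to\infty}\sum_{f\in H(N)}\left|\omega_f-|H(N)|^{-1}\right|\le Bq^{-1/2}$.
\end{lem}

\begin{proof}
Since $f$ is a twist of the Steinberg representation at $N$, the function $L(s,\Ad f)$ is a polynomial of degree $2n-6$ in $q^{-s}$, and it satisfies the Riemann Hypothesis. So the coefficient of $q^{-js}$ in $L(s,\Ad f)^{\pm1}$ is at most $2^{2n+j}q^{j/2}$. At $s=1$ we may therefore truncate both series at $j\le n/2$, with error $o(1)$.

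Away from $N$ we have $L(s,\Ad f)=\zeta(2s)\sum_D\lambda_f(D^2)|D|^{-s}$. The Euler factors of its reciprocal are $1-\lambda_f(P^2)(x-x^2)-x^3$, with $x=|P|^{-s}$. The truncated series involve only $\lambda_f(D)$ with $\deg D\le n$, for which Lemma \ref{lem:pet} with $\eta=0$ has no Kloosterman terms. Hence
\[
\sum_f\omega_fL(1,\Ad f)\to\zeta(2),\qquad\sum_f\frac{\omega_f}{L(1,\Ad f)}\to\frac1{\zeta(3)}.
\]
Multiplying these gives $|H(N)|\sum_f\omega_f^2\to\zeta(2)/\zeta(3)\le1+B/q$. Since $\sum_f\omega_f\to1$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
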